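\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}

\title{Impartial Selection from Approval Ballots\\ Loses a Nearly Logarithmic Number of Votes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study impartial selection, in which $n$ agents approve of one another and compete for a single prize, and no agent may influence her own probability of winning. The objective is to keep the winner's number of approvals close to the maximum. How small the expected difference can be made is an open problem, with published bounds ranging from a constant to a polynomial in $n$. In this paper, we show that the answer is $(\ln n)^{1+o(1)}$. Our main result is a distribution over ballots under which every randomized impartial mechanism misses the maximum by at least $\ln n/2^{O(\sqrt{\ln\ln n})}$ approvals with probability tending to 1. The construction resembles the event lotteries used in incentive-compatible forecasting competitions: each agent picks one criterion at random, grades her peers on it, and converts the grades to approvals by lottery. A simple mechanism with loss $O(\ln n)$ shows that the exponent cannot be improved. Moreover, the lower bound extends to approximately impartial mechanisms and to mechanisms that output a shortlist.
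\end{abstract}

\section{Introduction}

The formal study of groups that award a prize to one of their own members goes back to \citet{alon2011} and \citet{holzman2013}. Examples include professional associations choosing a player of the year and committees choosing a chair. If the prize goes to the agent with the most approvals, a contender can help herself by withholding approval from her rivals. An \emph{impartial} mechanism removes this temptation by making every agent's probability of winning independent of her own ballot.

Impartiality comes at the cost of sometimes passing over the most popular agent. \citet{fischer2015} show that a randomized mechanism can guarantee half of the maximum number of approvals in expectation, which is optimal. The worst cases have very few votes, however, and \citet{bousquet2014} show that the ratio can be brought close to 1 when the maximum is large. \citet{caragiannis2022} therefore propose to study the \emph{difference} between the maximum and the winner's expected number of approvals. For unrestricted approval ballots, they give a randomized mechanism that loses $O(n^{2/3}\ln^{1/3}n)$ votes, along with lower bounds for deterministic mechanisms and for a class of sampling mechanisms. \citet{cembrano2024} settle the deterministic case by showing that the trivial loss of $n-1$ is unavoidable. The randomized case has remained open. To our knowledge, no published lower bound for general randomized mechanisms grows with $n$.

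In this paper, we prove that the optimal loss $\alpha(n)$ of a randomized impartial mechanism satisfies
\[
  \frac{\ln n}{2^{O(\sqrt{\ln\ln n})}}\;\le\;\alpha(n)\;\le\;48\ln n+12 .
\]
The main contribution is the lower bound. It makes no assumption of symmetry, monotonicity, or computational efficiency, and it holds with high probability under a single distribution that the mechanism may know in advance. The upper bound has a short proof, which we include to show that the exponent of $\ln n$ is the right one.

Our mechanism builds on the Event Lotteries Forecasting Competition Mechanism (ELF) of \citet{witkowski2021}. ELF picks one of several events uniformly at random, scores the forecasters on that event, and uses the scores as the odds of a lottery. The odds are normalized additively, following \citet{kilgour2004}, so that an all-or-nothing outcome preserves the linear structure of the scores. Our lower bound has similar lotteries inside the ballots. Each agent picks one of several criteria uniformly at random and grades her peers on it. The grades are sums of simple terms, and this additive structure makes it hard to tell, from everyone else's ballots, which criterion she picked. Lotteries then turn the grades into approvals, with odds chosen so that the additive structure survives among the agents with the most votes. ELF's normalization itself gives the upper bound.

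We note that a logarithmic loss is familiar from differentially private selection \citep{mcsherry2007} and from smooth versions of the maximum \citep{epasto2020}. Lower bounds for those problems do not apply here. They restrict the effect of a ballot on the entire outcome, whereas an impartial mechanism may let one ballot redistribute the other agents' probabilities arbitrarily. We do borrow two devices from work on privacy: hiding a bounded shift with two-sided geometric noise \citep{dwork2006,ghosh2012}, and splitting a message into parts that are pooled with the parts of other messages \citep{ishai2006}.

\section{Model}

We consider $n\ge2$ agents, indexed by $i\in[n]=\{1,\dots,n\}$. Each agent submits a \emph{ballot}, which is a possibly empty set of other agents of whom she approves. A \emph{profile} $G$ lists all $n$ ballots. The \emph{score} $d_i(G)$ is the number of agents who approve of $i$, the maximum score is $\Delta(G)=\max_i d_i(G)$, and the \emph{gap} of $i$ is $\Delta(G)-d_i(G)$. We write $G_{-i}$ and $G_{-ij}$ for the profiles in which the ballots of $i$, or of both $i$ and $j$, are replaced by empty ballots.

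\begin{definition}
A \emph{selection mechanism} $f$ assigns to every profile $G$ winning probabilities $f_i(G)\ge0$ with $\sum_i f_i(G)\le1$. It is \emph{impartial} if $f_i(G)=f_i(G_{-i})$ for all $G$ and $i$.
\end{definition}

\begin{definition}
The \emph{loss} of $f$ on $G$ is $\Delta(G)-\sum_i f_i(G)d_i(G)$. We denote by $\alpha(n)$ the smallest worst-case loss of an impartial mechanism for $n$ agents.
\end{definition}

This is the multiple-nomination model of \citet{caragiannis2022}. Observe that a mechanism may leave the prize unawarded. Our lower bound allows this, and our mechanism never does it.

\section{Impartial Selection Using Additive Normalization}\label{sec:upper}

We begin with the benchmark against which the lower bound should be read. A natural way to favor high scores is the exponential mechanism of \citet{mcsherry2007}, which for $\eta\ge0$ selects $i$ with probability
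\[
  p_i^{\eta}(G)=\frac{e^{\eta d_i(G)}}{\sum_j e^{\eta d_j(G)}} .
\]
For $\eta>0$ it is not impartial, since every approval that $i$ gives enlarges the denominator. \citet{witkowski2021} meet the same difficulty with multiplicative normalization. In their solution, forecaster $i$ with score $R_i\in[0,1]$ wins with probability $\frac1n+\sum_{j\ne i}\frac{R_i-R_j}{n(n-1)}$. That is, everyone starts with $1/n$, and probability changes hands only through pairwise transfers.

\subsection{Mechanism}

We use transfers that ignore the ballots of both parties. Let $T=\lceil\log_2n\rceil+1$, $\eta_0=0$, and $\eta_t=2^{t-T}$ for $1\le t\le T$. The mechanism selects $i$ with probability
\begin{equation}\label{eq:mech}
  f_i(G)=\frac1n+\sum_{t=0}^{T-1}\sum_{j=1}^n\bigl(F^t_{ji}-F^t_{ij}\bigr),
  \quad\text{where}\quad
  F^t_{ij}=e^{-9\eta_{t+1}}\,p_i^{\eta_t}(G_{-ij})\,p_j^{\eta_{t+1}}(G_{-ij}).
\end{equation}

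\subsection{Incentive and Accuracy Analysis}

\begin{proposition}\label{prop:upper}
Equation~\eqref{eq:mech} defines an impartial mechanism that always awards the prize and has loss at most $48\ln n+12$.
\end{proposition}

Stage $t$ moves most of the probability from one exponential lottery to a sharper one. A small part stays behind, which ensures that no agent passes on more than she has received. All proofs are in the appendix.

\section{Lottery Ballots and the Limits of Impartial Selection}\label{sec:lower}

Our main result is that no impartial mechanism does substantially better.

\begin{theorem}\label{thm:main}
There is a constant $c_0$ such that, for all sufficiently large $n$, there exist an integer $m\ge\ln n/2^{c_0\sqrt{\ln\ln n}}$ and a distribution over profiles under which every impartial mechanism selects an agent with gap less than $m/2$ with probability at most $13/m$. In particular, $\alpha(n)\ge m/4$.
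\end{theorem}

\begin{corollary}
$\alpha(n)=(\ln n)^{1+o(1)}$.
\end{corollary}

For intuition, think of candidates who are described by $m$ criteria, with a hidden state that determines who leads each criterion. A candidate with a small gap must lead most of them. Every candidate bases her ballot on one random criterion, and an impartial mechanism has to decide on her without knowing which. We arrange matters so that, as far as the mechanism can tell, each criterion that she appears to lead is at least about as likely to be the one she picked as any other. But if she picked such a criterion, the true state is of a rare kind. A mechanism that often selects leading candidates would thus have to award more than one prize in the rare states.

Throughout, $m$ is a sufficiently large even integer, and
\[
  W=m^3,\qquad r=\Bigl\lceil\sqrt{\log_2(2W)}\,\Bigr\rceil,\qquad K=2^{r+1},\qquad Q=\frac{W^K}{m^2},\qquad s=rK^2W^K .
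\]
Note that $(K/2)^r\ge2W$. A \emph{type} $\tau=(w,x)$ consists of a \emph{class} $w\in[Q]$ and a vector $x\in[s]^r$. We denote the set of types by $\cT$ and let
\[
  L=3^r\bigl\lceil\ln(m^2r2^r|\cT|)\bigr\rceil,\qquad H=6r^22^rL,\qquad B=m^3|\cT|,\qquad N=mB^H .
\]
A \emph{value} is an element of $\cV=\cT\times[N]$, so that there are $N$ values of each type. The \emph{candidates} are the vectors $g=(g_1,\dots,g_m)\in\cV^m$, with one value per criterion. Their number is $C=|\cV|^m$.

\subsection{Ballots}

Type $\tau=(w,x)$ gives type $\tau'=(w',x')$ the \emph{grade}
\[
  \delta(\tau,\tau')=\one(w=w')\sum_{i=1}^r\one(x_i\ne x_i')\in\{0,\dots,r\}.
\]
Grade $j$ is converted into the approval probability
\[
  q_j=\frac{1-B^{-j}}{1-B^{-r}}\in[0,1].
\]
These odds are chosen so that a Bernoulli variable $b$ with mean $q_j$ satisfies
\begin{equation}\label{eq:odds}
  \E\bigl[B^{-rb}\bigr]=1-q_j(1-B^{-r})=B^{-j}.
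\end{equation}

\begin{definition}
The \emph{lottery ballot} of candidate $g$ is drawn as follows.
\begin{enumerate}
\item Pick a criterion $\ell_g\in[m]$ uniformly at random, and let $\tau$ be the type of $g_{\ell_g}$.
\item Independently for each value $v\in\cV$, draw $b_g(v)\in\{0,1\}$ with mean $q_{\delta(\tau,\tau')}$, where $\tau'$ is the type of $v$.
\item Approve of every candidate $g'$ with $b_g(g'_{\ell_g})=1$.
\end{enumerate}
\end{definition}

Since $q_0=0$, no candidate approves of herself.

\subsection{States}

A \emph{state} $\theta$ specifies two integer arrays for each criterion, the \emph{counts} $c$ and the \emph{noise} $\xi$. We omit the criterion from the notation when it is clear. The arrays are drawn independently of each other and across criteria.

For the counts, every class $w$ independently draws a \emph{size} $k_w\in\{0,1,2,\dots\}$ from
\[
  \pi(k)=\frac1Z\cdot
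  \begin{cases}W^k & \text{if } k\le K,\\ W^K2^{K-k} & \text{if } k>K,\end{cases}
\]
where the normalizing constant satisfies $2W^K\le Z\le3W^K$. The class then draws $k_w$ independent uniform points of $[s]^r$. The count $c_{w,i,a}$ is the number of these points whose $i$th coordinate is $a$. The state records only the counts, not the points. The counts determine the size, since $k_w=\sum_ac_{w,i,a}$ for every $i$.

The noise has one entry $\xi_{j,w,I,a}$ for each $j\in\{2,\dots,r\}$, $w\in[Q]$, $I\subseteq[r]$, and $a\in[s]^I$. The entries are independent, and each takes the value $t\in\mathbb{Z}$ with probability proportional to $\exp(-|t|/3^r)$. We write $\mu(\theta)$ for the probability of state $\theta$, and set $\mu=0$ on arrays with a negative count.

\begin{definition}
Type $(w,x)$ is a \emph{leader} in a criterion if $k_w=1$ and $c_{w,i,x_i}=1$ for all $i\in[r]$. Candidate $g$ \emph{leads} criterion $\ell$ if the type of $g_\ell$ is a leader there. A state is \emph{regular} if, in every criterion, no class has size 0, some class has size 1, all counts are at most 1, and all noise entries have absolute value at most $L$.
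\end{definition}

The rare states mentioned above are those with an \emph{empty} class, that is, a class of size 0.

\begin{lemma}\label{lem:regular}
The state has an empty class with probability at most $1/(2m)$, and it is regular with probability at least $1-3/m$.
\end{lemma}

Removing a lottery ballot will turn out to act like a shift of the state. Fix a candidate $g$ and a criterion $\ell$, and let $(w,x)$ be the type of $g_\ell$. The \emph{shift} $\sigma_{g,\ell}$ changes only criterion $\ell$. It adds 1 to $c_{w,i,x_i}$ for every $i\in[r]$, and it adds
\[
  \beta_{j,I}=(-1)^{|I|-(r-j)}\binom{|I|}{r-j}
\]
to $\xi_{j,w,I,x_I}$ for every $j\in\{2,\dots,r\}$ and $I\subseteq[r]$, where $x_I$ is the restriction of $x$ to $I$. Observe that
\begin{equation}\label{eq:beta}
  \sum_{j,I}|\beta_{j,I}|\le\sum_{I\subseteq[r]}2^{|I|}=3^r\le L .
\end{equation}
The next lemma compares the $m$ ways in which a shifted state can have arisen.

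\begin{lemma}\label{lem:ratio}
Let $\theta'$ be a state whose counts are all at most 2, and let $\omega=s^r/W$. For every candidate $g$ and criterion $\ell$,
\[
  \mu(\theta'-\sigma_{g,\ell})\le e\,\omega\,\mu(\theta').
\]
If $g$ leads $\ell$ in $\theta'$, then $\theta'-\sigma_{g,\ell}$ is a state with an empty class, and
\[
  \mu(\theta'-\sigma_{g,\ell})\ge e^{-1}\omega\,\mu(\theta').
\]
\end{lemma}

This is where we need grades with more than two values. For classes of size at most $K$, the upper bound comes from the growth of $\pi$. That growth cannot continue for long, because the number of classes is exponential in $K$. For larger classes, the bound comes from the fact that the counts of $k$ points are consistent with about $k^r$ recombinations of their coordinates. The larger $r$ is, the smaller $K$ can be.

\subsection{Levels}

We next translate states into numbers of votes. Call a state \emph{admissible} if all its noise entries have absolute value at most $3L$. For an admissible state, a criterion, and a type $\tau=(w,x)$, define
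\begin{align*}
  \varphi(\tau)&=\sum_{i=1}^r\bigl(k_w-c_{w,i,x_i}\bigr),\\
  \nu_j(\tau)&=3\cdot2^rL+\sum_{I\subseteq[r]}\xi_{j,w,I,x_I}\qquad(2\le j\le r),\\
  \nu_1(\tau)&=H+\varphi(\tau)-\sum_{j=2}^rj\,\nu_j(\tau).
\end{align*}
All of these are non-negative integers, since $0\le\nu_j(\tau)\le6\cdot2^rL$ for $j\ge2$ and $H=6r^22^rL$. In criterion $\ell$, each value $v$ of type $\tau$ receives the random \emph{level}
\begin{equation}\label{eq:level}
  y_\ell(v)=\Gamma-\sum_{j=1}^r\mathrm{Binomial}\bigl(\nu_j(\tau),q_j\bigr),
\end{equation}
where $\Gamma$ is geometric with $\Pr(\Gamma\ge t)=B^{-rt}$ for $t=0,1,2,\dots$. Given the state, all random variables in~\eqref{eq:level} are independent and are drawn afresh for each $\ell$ and $v$. If the state is not admissible, all levels are 0.

\begin{lemma}\label{lem:levels}
Given any regular state, the following hold in all criteria simultaneously with probability at least $1-2/m$: some value has level at least 0, every value whose type is not a leader has level at most $-1$, and all levels have absolute value at most $|\cV|$.
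\end{lemma}

The lottery ballots are drawn independently of each other, of the state, and of the levels. The \emph{view} of candidate $g$ is the array of levels with her own ballot taken out,
\[
  z_\ell(v)=y_\ell(v)-\one(\ell=\ell_g)\,b_g(v).
\]

\begin{lemma}\label{lem:view}
Suppose that $\theta$ and $\theta+\sigma_{g,\ell}$ are admissible. Given state $\theta$ and $\ell_g=\ell$, the view of $g$ has the same distribution as the levels in state $\theta+\sigma_{g,\ell}$.
\end{lemma}

Together, the two lemmas explain the choice of odds and the role of the noise. Removing a lottery ballot changes the distribution of a level in a way that is not linear in the grade. Without noise, this would reveal which coordinates belong to the same point. The noise hides the nonlinear part, but it is large enough that it might seem to drown out the leaders. Equation~\eqref{eq:odds} prevents this: the probability of reaching level 0 depends only on $\sum_jj\,\nu_j(\tau)=H+\varphi(\tau)$, from which the noise cancels exactly.

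\subsection{Accuracy of Impartial Mechanisms}

The profile has the $C$ candidates and $4C$ further agents, whom we call \emph{helpers}. Any remaining agents submit empty ballots. The candidates submit their lottery ballots. For each candidate $g$, let
\begin{equation}\label{eq:helpers}
  h(g)=3C+\sum_{\ell=1}^my_\ell(g_\ell)-\bigl|\{\text{candidates who approve of }g\}\bigr| .
\end{equation}
Helper $t\in[4C]$ approves of exactly those candidates $g$ with $t\le h(g)$. When the levels are bounded as in Lemma~\ref{lem:levels}, the score of a candidate is therefore $3C$ plus the sum of her levels.

\begin{lemma}\label{lem:key}
For every impartial mechanism, the probability that the state is regular and the winner is a candidate who leads more than $m/2$ criteria is at most $e^2/m$.
\end{lemma}

The proof observes that the ballots of everyone but $g$ depend on the state only through her view, and then applies Lemmas~\ref{lem:ratio} and~\ref{lem:view}. Theorem~\ref{thm:main} follows because the winner loses at least one vote for each criterion that she does not lead, while $\ln C=m\cdot2^{O(r)}$.

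\section{Discussion}

In this section, we give two extensions of Theorem~\ref{thm:main} and describe what it leaves open.

\subsection{Approximate Impartiality and Shortlists}

One might hope to escape the lower bound by tolerating some manipulation or by naming several agents. Consider a rule that outputs a random set of at most $\kappa$ agents and includes agent $i$ with probability $f_i(G)$. Call it \emph{$\Lambda$-impartial} if $f_i(G)\le\Lambda f_i(G')$ whenever $G$ and $G'$ differ only in the ballot of $i$.

\begin{corollary}\label{cor:approx}
Under the distribution of Theorem~\ref{thm:main}, a $\Lambda$-impartial rule that outputs at most $\kappa$ agents includes an agent with gap less than $m/2$ with probability at most $13\kappa\Lambda^2/m$.
\end{corollary}

In particular, if $\kappa\Lambda^2\le(\ln n)^{1-\epsilon}$ for a fixed $\epsilon>0$, then with probability tending to 1 every agent on the shortlist is at least $(\ln n)^{1-o(1)}$ votes behind.

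\subsection{Ballots of Bounded Length}

Every ballot in our construction is a set of candidates. If ballots are limited to $k<n$ approvals, we can carry out the construction on $k$ of the agents and let the others abstain. The proof is unchanged, and it gives a loss of at least $(\ln k)^{1-o(1)}$ as $k$ grows, for every $n>k$.

\subsection{The Remaining Factor}

We have determined the exponent of $\ln n$ but not the exact order of $\alpha(n)$. The factor $2^{O(\sqrt{\ln\ln n})}$ between our bounds comes from balancing two costs. The classes require $K$ to be of order $W^{1/r}$, and the noise has magnitude exponential in $r$. We do not know whether $\alpha(n)=o(\ln n)$. The lower bound is also asymptotic, and we have not tried to optimize it for groups of practical size.

\section{Conclusion}

With unrestricted approval ballots, deterministic impartial mechanisms can lose all $n-1$ votes. We have shown that randomization reduces the optimal loss to $(\ln n)^{1+o(1)}$. Both directions use lotteries. Used by the mechanism, additively normalized lotteries give a logarithmic loss. Used by the voters, lotteries on a randomly chosen criterion make a nearly logarithmic loss unavoidable. Up to a lower-order factor, preventing agents from influencing their own chances thus costs as many votes as the exponential mechanism pays to limit their influence on everyone's chances.

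\appendix

\section{Proof of Proposition~\ref{prop:upper}}

No term of $f_i(G)$ in~\eqref{eq:mech} depends on the ballot of $i$, so $f_i(G)=f_i(G_{-i})$. Every transfer is added once and subtracted once, so $\sum_if_i(G)=1$. It remains to show non-negativity and to bound the loss.

Write $p^t_i=p_i^{\eta_t}(G)$. Deleting one ballot multiplies the numerator and the denominator of $p_i^\eta$ by factors in $[e^{-\eta},1]$. Deleting at most two ballots therefore changes $p_i^\eta$ by a factor in $[e^{-2\eta},e^{2\eta}]$. Since $2(\eta_t+\eta_{t+1})\le3\eta_{t+1}$,
\[
  e^{-12\eta_{t+1}}\,p_i^tp_j^{t+1}\le F^t_{ij}\le e^{-6\eta_{t+1}}\,p_i^tp_j^{t+1}.
\]
Let $\mathrm{in}^0_i=1/n=p^0_i$ and $\mathrm{in}^t_i=\sum_jF^{t-1}_{ji}$ for $1\le t\le T$. Let $\mathrm{out}^t_i=\sum_jF^t_{ij}$ for $t<T$. Using $\eta_{t+1}=2\eta_t$ for $t\ge1$, we obtain for all $0\le t<T$ that
\[
  e^{-12\eta_{t+1}}p_i^t\le\mathrm{out}^t_i\le e^{-6\eta_{t+1}}p_i^t\le\mathrm{in}^t_i\le p_i^t .
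\]
Moreover, $0\le\mathrm{in}^T_i\le p_i^T$. Since $f_i(G)=\mathrm{in}_i^T+\sum_{t<T}(\mathrm{in}^t_i-\mathrm{out}^t_i)$, it follows that
\[
  0\le f_i(G)\le p_i^T+12\sum_{t=0}^{T-1}\eta_{t+1}\,p_i^t .
\]

Let $\gamma(\eta)$ be the expected gap under $p^\eta(G)$. Then $\gamma=-\Psi'$ for the convex function $\Psi(\eta)=\ln\sum_ie^{-\eta(\Delta(G)-d_i(G))}$. Hence $\gamma$ is non-increasing, and $\int_0^1\gamma(\eta)\,d\eta=\Psi(0)-\Psi(1)\le\ln n$. The loss is at most $\gamma(\eta_T)+12\sum_{t<T}\eta_{t+1}\gamma(\eta_t)$. The term with $t=0$ contributes at most $12\eta_1n\le12$. For the other terms we use $\eta_{t+1}\le4(\eta_t-\eta_{t-1})$ and $1\le2(\eta_T-\eta_{T-1})$. The loss is thus at most
\[
  12+48\sum_{t=1}^T(\eta_t-\eta_{t-1})\gamma(\eta_t)\le12+48\int_0^1\gamma(\eta)\,d\eta\le12+48\ln n .
\]
\hfill$\square$

\section{Proof of Lemma~\ref{lem:regular}}

We bound the probability that each of the four conditions fails in some criterion.

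First, there are $mQ$ classes in total, so some class is empty with probability at most $mQ/Z\le1/(2m)$.

Second, $Q\pi(1)=QW/Z\ge m/3$, so some criterion has no class of size 1 with probability at most $me^{-m/3}$.

Third, $\pi(K+t)\le2^{-t-1}$ for $t\ge1$, and $K\ge8$. Hence
\[
  \E[k_w^2]\le K^2+\sum_{t\ge1}(K+t)^22^{-t-1}=K^2+\tfrac12(K^2+4K+6)\le2K^2 .
\]
A class has a count above 1 only if two of its points share a coordinate, which has probability at most $r\E[k_w^2]/(2s)\le W^{-K}$. Summing over all classes gives $mQW^{-K}=1/m$.

Fourth, with $\rho=\exp(-3^{-r})$, a noise entry exceeds $L$ in absolute value with probability $2\rho^{L+1}/(1+\rho)\le\rho^L\le1/(m^2r2^r|\cT|)$. There are at most $mr2^r|\cT|$ entries, so their total contribution is at most $1/m$.

For large $m$, the four bounds sum to at most $3/m$. \hfill$\square$

\section{Proof of Lemma~\ref{lem:ratio}}

Let $(w,x)$ be the type of $g_\ell$. Let $k$ be the size of class $w$ in criterion $\ell$ of $\theta'$, and write $c_i=c_{w,i,x_i}$. If some $c_i=0$, then $\mu(\theta'-\sigma_{g,\ell})=0$ and $g$ does not lead $\ell$, so there is nothing to prove. Assume that all $c_i\ge1$.

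Given the size $k$, the $r$ count vectors of the class are independent, and the $i$th has probability $s^{-k}\,k!/\prod_ac_{w,i,a}!$. Lowering both $k$ and $c_i$ by 1 multiplies this expression by $sc_i/k$. By~\eqref{eq:beta}, subtracting the shift multiplies the probability of the noise by some $\lambda\in[e^{-1},e]$. Therefore
\[
  \frac{\mu(\theta'-\sigma_{g,\ell})}{\mu(\theta')}=\lambda\,s^r\,\frac{\pi(k-1)}{\pi(k)}\prod_{i=1}^r\frac{c_i}{k}.
\]
If $k\le K$, then $\pi(k-1)/\pi(k)=1/W$ and the product is at most 1. If $k>K$, then $\pi(k-1)/\pi(k)=2$ and the product is at most $(2/K)^r\le1/(2W)$. In both cases the ratio is at most $e\omega$.

If $g$ leads $\ell$, then $k=1$ and all $c_i=1$. The ratio is then $\lambda\omega\ge e^{-1}\omega$, and class $w$ is empty in $\theta'-\sigma_{g,\ell}$. \hfill$\square$

\section{Proof of Lemma~\ref{lem:levels}}

A regular state is admissible. Fix a criterion $\ell$ and a value $v$ of type $\tau=(w,x)$, and let $S\ge0$ be the sum of the binomial variables in~\eqref{eq:level}. By independence and~\eqref{eq:odds},
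\[
  \Pr\bigl(y_\ell(v)\ge0\bigr)=\Pr(\Gamma\ge S)=\E\bigl[B^{-rS}\bigr]=\prod_{j=1}^rB^{-j\nu_j(\tau)}=B^{-H-\varphi(\tau)}.
\]
We have $\varphi(\tau)=0$ if and only if $c_{w,i,x_i}=k_w$ for all $i$. In a regular state, $k_w\ge1$ and all counts are at most 1, so this holds if and only if $\tau$ is a leader.

The criterion has a class of size 1 and hence a leader. The probability that none of its $N$ values reaches level 0 is $(1-B^{-H})^N\le e^{-m}$. The probability that some value whose type is not a leader reaches level 0 is at most $|\cT|NB^{-H-1}=1/m^2$.

Finally, all counts being at most 1 implies $k_w\le s$. Thus $S\le H+\varphi(\tau)\le H+rs\le|\cV|$, and no level is below $-|\cV|$. A level exceeds $|\cV|$ only if $\Gamma$ does, which has probability at most $2^{-|\cV|}$. Summing over criteria, the total failure probability is at most $me^{-m}+1/m+m|\cV|2^{-|\cV|}$. Since $|\cV|\ge m$, this is at most $2/m$ for large $m$. \hfill$\square$

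\section{Proof of Lemma~\ref{lem:view}}

Let $\tau=(w,x)$ be the type of $g_\ell$. We claim that, in criterion $\ell$, the shift increases $\nu_j(\tau')$ by exactly $\one(\delta(\tau,\tau')=j)$ for every type $\tau'=(w',x')$ and every $j\in[r]$.

If $w'\ne w$, nothing changes and the grade is 0, as claimed. Suppose that $w'=w$, and let $J=\{i:x_i=x_i'\}$, so that the grade is $\delta=r-|J|$. For $j\ge2$, the entry $\xi_{j,w,I,x'_I}$ is shifted by $\beta_{j,I}$ if $I\subseteq J$ and is unchanged otherwise. Hence $\nu_j(\tau')$ increases by
\[
  \sum_{I\subseteq J}\beta_{j,I}
  =\sum_{\substack{A\subseteq J\\|A|=r-j}}\ \sum_{A\subseteq I\subseteq J}(-1)^{|I|-|A|}
  =\one(|J|=r-j)=\one(\delta=j),
\]
because the inner sum vanishes unless $A=J$. The size $k_w$ increases by 1, and $c_{w,i,x_i'}$ increases by $\one(i\in J)$, so $\varphi(\tau')$ increases by $\delta$. It follows that $\nu_1(\tau')$ increases by $\delta-\delta\cdot\one(\delta\ge2)=\one(\delta=1)$. This proves the claim.

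In criterion $\ell$, the view subtracts from the level of each value of type $\tau'$ an independent Bernoulli variable with mean $q_{\delta(\tau,\tau')}$. For grade 0 this variable is 0. For grade $j\ge1$ it is one additional trial in the $j$th binomial variable of~\eqref{eq:level}. By the claim, the result has the distribution of a level in state $\theta+\sigma_{g,\ell}$. The entries of the view remain independent, and the other criteria are unchanged. \hfill$\square$

\section{Proof of Lemma~\ref{lem:key}}

Fix a candidate $g$ and let $z$ be her view. For every candidate $g'$, Equation~\eqref{eq:helpers} can be written as
\[
  h(g')=3C+\sum_{\ell=1}^mz_\ell(g'_\ell)-\bigl|\{\text{candidates other than $g$ who approve of }g'\}\bigr| .
\]
Thus the profile $G_{-g}$ is determined by $z$ and the ballots of the other candidates. Those ballots are independent of $(\theta,y,\ell_g,b_g)$. By impartiality, the probability that $g$ wins given $(\theta,y,\ell_g,b_g)$ is therefore a function of $z$ alone. For an admissible state $\theta'$, let $u_g(\theta')\ge0$ be the expectation of this function when $z$ is distributed as the levels in $\theta'$. By Lemma~\ref{lem:view}, whenever $\theta$ and $\theta+\sigma_{g,\ell}$ are admissible,
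\begin{equation}\label{eq:joint}
  \Pr\bigl(g\text{ wins, the state is }\theta,\ \ell_g=\ell\bigr)=\frac1m\,\mu(\theta)\,u_g(\theta+\sigma_{g,\ell}).
\end{equation}

Let $\mathcal{E}_g$ be the event that $g$ wins, the state is regular, and $g$ leads more than $m/2$ criteria. Let $\mathcal{A}_g$ be the set of all states $\theta+\sigma_{g,\ell}$, where $\ell\in[m]$ and $\theta$ is a regular state in which $g$ leads more than $m/2$ criteria. Every $\theta'\in\mathcal{A}_g$ has three properties.
\begin{enumerate}
\item Its counts are at most 2.
\item By~\eqref{eq:beta}, its noise entries have absolute value at most $2L$. Hence $\theta'$ is admissible, and so is every $\theta'-\sigma_{g,\ell}$ whose counts are non-negative.
\item The set $J_g(\theta')$ of criteria that $g$ leads in $\theta'$ has at least $m/2$ elements, since $m$ is even and a shift changes only one criterion.
\end{enumerate}
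By the first and third properties and Lemma~\ref{lem:ratio},
\[
  \sum_{\ell=1}^m\mu(\theta'-\sigma_{g,\ell})\le m\,e\,\omega\,\mu(\theta')\le2e^2\sum_{\ell\in J_g(\theta')}\mu(\theta'-\sigma_{g,\ell}).
\]
The second property allows us to apply~\eqref{eq:joint} in the first and last steps of
\begin{align*}
  \Pr(\mathcal{E}_g)
  &\le\frac1m\sum_{\theta'\in\mathcal{A}_g}u_g(\theta')\sum_{\ell=1}^m\mu(\theta'-\sigma_{g,\ell})\\
  &\le\frac{2e^2}m\sum_{\theta'\in\mathcal{A}_g}u_g(\theta')\sum_{\ell\in J_g(\theta')}\mu(\theta'-\sigma_{g,\ell})\\
  &\le2e^2\Pr\bigl(g\text{ wins and the state has an empty class}\bigr).
\end{align*}
The last step also uses that the pairs $(\theta'-\sigma_{g,\ell},\ell)$ in the sum are distinct, and that each of these states has an empty class by Lemma~\ref{lem:ratio}.

We now sum over $g$. There is at most one winner, so Lemma~\ref{lem:regular} gives
\[
  \sum_g\Pr(\mathcal{E}_g)\le2e^2\Pr(\text{the state has an empty class})\le\frac{e^2}m .
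\]
\hfill$\square$

\section{Proof of Theorem~\ref{thm:main}}

Suppose first that $5C\le n$, so that the profile is well defined, and fix an impartial mechanism. By Lemmas~\ref{lem:regular}, \ref{lem:levels}, and~\ref{lem:key}, the following all hold except with probability $(3+2+e^2)/m\le13/m$: the state is regular, the conclusions of Lemma~\ref{lem:levels} hold, and no candidate who leads more than $m/2$ criteria wins. Consider any such outcome.

Since $m|\cV|\le C$, we have $C\le h(g)\le4C$ for every candidate $g$. Hence exactly $h(g)$ helpers approve of $g$, and her score is $3C+\sum_\ell y_\ell(g_\ell)\ge2C$. All other agents have score 0 and gap at least $2C\ge m/2$. Every vector of values is a candidate, so the gap of candidate $g$ is
\[
  \sum_{\ell=1}^m\Bigl(\max_{v\in\cV}y_\ell(v)-y_\ell(g_\ell)\Bigr).
\]
Each term is non-negative, and it is at least 1 if $g$ does not lead $\ell$. The winner, if there is one, thus has gap at least $m/2$. If there is no winner, the mechanism loses $\Delta(G)\ge m/2$. For $m\ge26$, the expected loss is therefore at least $(1-13/m)\,m/2\ge m/4$, and some profile has at least this loss.

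It remains to choose $m$. We have $\ln W=O(r^2)$ and $K=2^{r+1}$. Hence $\ln Q$ and $\ln s$ are $O(r^22^r)$, and $\ln|\cT|$ and $\ln B$ are $O(r^32^r)$. This gives $L=O(r^36^r)$ and $H=O(r^512^r)$, so that
\[
  \ln|\cV|=\ln|\cT|+\ln m+H\ln B=O(r^824^r).
\]
Since $r=O(\sqrt{\ln m})$, there is a constant $c_1>0$ with $\ln(5C)\le m\cdot2^{c_1\sqrt{\ln m}}$ for all large $m$. Given $n$, let $m$ be the largest even integer that is at most $\ln n/2^{c_1\sqrt{\ln\ln n}}$. Then $m$ tends to infinity with $n$, and $m\le\ln n$ implies $\ln(5C)\le\ln n$. The theorem follows with $c_0=c_1+1$. \hfill$\square$

\section{Proof of Corollary~\ref{cor:approx}}

Define $f'_i(G)=f_i(G_{-i})/(\kappa\Lambda)$. Then $f_i(G)/(\kappa\Lambda^2)\le f'_i(G)\le f_i(G)/\kappa$. Since $\sum_if_i(G)\le\kappa$, the upper bound shows that $f'$ is a selection mechanism, and it is impartial by construction. By the lower bound and Theorem~\ref{thm:main}, the expected number of agents with gap less than $m/2$ that $f$ includes is at most $13\kappa\Lambda^2/m$. \hfill$\square$

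\end{document}
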